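\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\re}{Re}

\title{Additive white noise destroys the Swift--Hohenberg bifurcation on the whole line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that arbitrarily weak space-time white noise removes the bifurcation of the Swift--Hohenberg equation on the real line, in the following sense. For every value of the bifurcation parameter there is exactly one invariant measure. It depends analytically on the parameter and attracts the laws of all solutions exponentially fast, uniformly in the initial condition.

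Just above onset we determine the rate for small noise. It obeys an Arrhenius law whose barrier is the energy of one phase slip. Sufficiently close to bifurcation the random attractor is a single point. No monotonicity is used.
\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this paper is to decide whether arbitrarily weak additive noise removes a pattern-forming bifurcation on an unbounded domain. We study
\begin{equation}\label{e:SH}
du=[-(1+\partial_x^2)^2u+\nu u-u^3]\,dt+\sigma\,dW,\qquad x\in\R,
\end{equation}
where $\partial_tW$ is space-time white noise and the initial condition is any locally square integrable function. Without noise the zero solution loses stability at $\nu=0$, and for small $\nu>0$ there is a continuum of stable rolls, indexed by their phase and wave number. The equation has no maximum principle, and its energy is not convex.

Our first result, Theorem~\ref{t:mix}, says that for \emph{every} $\nu\in\R$ and \emph{every} $\sigma>0$ there is a unique invariant measure. It is analytic in $\nu$, and the law of any solution converges to it locally at an exponential rate $\lambda(\nu,\sigma)>0$. Thus both the phase and the wave number of the rolls are forgotten. The deterministic bifurcation remains visible in the size of the rate. Our second result, Theorem~\ref{t:arr}, is the sharp law
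\begin{equation}\label{e:law}
\lambda(\nu,\sigma)=\nu\exp\Big\{-\Big(\frac{16\sqrt2}{9}+o(1)\Big)\frac{\nu^{3/2}}{\sigma^2}\Big\}
\qquad\text{as }\nu\downarrow0,\quad \frac{\sigma^2}{\nu^{3/2}}\to0 .
\end{equation}
Here the domain is already infinite, and no relation between the two limits is needed. Our third result, Theorem~\ref{t:stab}, is pathwise. For $|\nu|\le c\sigma^{4/3}$ all solutions driven by the same noise collapse to one stationary solution at a rate of order $\sigma^{4/3}$. By \eqref{e:law}, this range is optimal up to the constant for a collapse at that rate.

The question goes back to Crauel \& Flandoli \cite{CF}, who showed that additive noise destroys the scalar pitchfork bifurcation. Caraballo, Crauel, Langa \& Robinson \cite{CCLR} extended this to the Chafee--Infante equation by monotonicity. Without monotonicity there are the results of Flandoli, Gess \& Scheutzow \cite{FGS} for SDEs and of Gess \& Tsatsoulis \cite{GT} for systems on a circle. Our starting point is the work of Bianchi, Bl\"omker \& Yang \cite{BBY} on Swift--Hohenberg on the line. They proved stabilization by spatially constant noise for $\nu$ up to order $\sigma^2$. They left open mixing, the effect of arbitrarily small noise, and general translation-invariant noise.

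For white noise, Bl\"omker, Hairer \& Pavliotis \cite{BHP} derived a stochastic Ginzburg--Landau equation in the regime $\nu=O(\sigma^{4/3})$ on large bounded domains, including a result on invariant measures. Bianchi, Bl\"omker \& Schneider \cite{BBS} proved the approximation on the line for finite times. That noise restores the symmetry in one dimension is expected in physics; see the review by San Miguel \& Toral \cite{ST}.

Let us also discuss the ergodic theory on unbounded domains. Eckmann \& Hairer \cite{EH} constructed invariant measures for Ginzburg--Landau equations with homogeneous noise. Nersesyan \& Zhao \cite{NZ} proved mixing for a damped equation with noise that is square integrable in space. Funaki \cite{Fu} identified reversible measures with Gibbs measures. Bignamini, De Vecchi \& Villanueva Mariz \cite{BDV} recently showed, for a class of gradient equations on the line, that invariant measures fixed by a translation are reversible.

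Closest in method is the uniqueness theorem of Bauerschmidt, Dagallier \& Weber \cite{BDW} for the $\varphi^4_2$ dynamics above the critical temperature. Like them, we follow the strategy of Holley \& Stroock \cite{HS}, which Zegarli\'nski \cite{Ze} applied to one-dimensional lattices of unbounded spins. It combines a bound on the speed of propagation with a logarithmic Sobolev inequality that is uniform in the volume. In \cite{BDW} that inequality rests on ferromagnetic correlation inequalities, which are not available for \eqref{e:SH}.

The barrier in \eqref{e:law} is the one computed by Langer \& Ambegaokar \cite{LA} for superconducting wires. Rigorous Kramers laws for bistable SPDEs on a fixed bounded interval were obtained, among others, by Berglund \& Gentz \cite{BG}. Caputo, Ott \& Shapira \cite{COS} studied the bottleneck caused by the winding number in the periodic XY chain, with constants depending on its length. These results do not control an infinite domain, on which defects are always present somewhere.

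Our proof of \eqref{e:law} rests on the following observation. On a cell of length $\ell$ any mismatch of phases can be repaired at an energy cost of order $1/\ell$. Hence neighbouring cells interact only weakly on the exponential scale, and the passage from a pair of cells to the whole line changes the Arrhenius exponent by an amount that vanishes as $\ell\to\infty$. Large deviations are then needed on a fixed interval only.

Section~\ref{s:est} contains the rescaling and the basic estimate. In Section~\ref{s:set} we construct solutions and Gibbs measures. Mixing is proved in Section~\ref{s:mix}, the law \eqref{e:law} in Section~\ref{s:gap}, and stabilization in Section~\ref{s:stab}, which ends with the cases that remain open.

\section{Spaces and Estimates}\label{s:est}

The state space is $\cX=L^2_{\rm loc}(\R)$, and $\|\cdot\|$ is the $L^2$-norm. A \emph{local observable} is a bounded Lipschitz function of $u|_{(-R,R)}\in L^2(-R,R)$, for some $R$.

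The substitution $u(t,x)=\e v(\e^2t,\e x)$ turns \eqref{e:SH} into
\begin{equation}\label{e:v}
dv=[-D^2v-V'(v)]\,dt+\sqrt{2/\beta}\,dW,
\end{equation}
where
\[
D=\e^{-1}+\e\partial_x^2,\qquad V(v)=\tfrac14v^4-\tfrac\tau2v^2+\tfrac16,\qquad
\tau=\frac{\nu}{\e^2},\qquad \beta=\frac{2\e^3}{\sigma^2}.
\]
We always take $\max(|\nu|^{1/2},\sigma^{2/3})\le\e\le\e_0$, so that $|\tau|\le1$ and $\beta\ge2$. The number $\e_0$ is arbitrary and need not be small. Positive constants $c,C$ depend only on $\e_0$.

For a real $C^1$-function $v$ define its \emph{data} and its \emph{amplitude} by
\[
z_v=v-i\e v',\qquad A_v=e^{-ix/\e}z_v .
\]
Then we have the exact identities
\begin{equation}\label{e:amp}
v=\re(A_ve^{ix/\e}),\qquad A_v'=-ie^{-ix/\e}Dv .
\end{equation}
In particular, for $w\in H^2_0(I)$,
\begin{equation}\label{e:poi}
\|w\|\le\pi^{-1}|I|\,\|Dw\|,\qquad \sup|z_w|\le|I|^{1/2}\|Dw\| .
\end{equation}

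A \emph{cut-off} is a function $\chi=\phi^4$ with $0\le\phi\le1$ smooth and compactly supported. We write $\omega_\chi=\chi'^2+\chi''^2+\chi'^4/\chi^2$. If $|\phi'|,|\phi''|\le C$, then $\omega_\chi\le C\chi$.

\begin{lemma}\label{l:loc}
For every cut-off $\chi$ and every $w\in H^2_{\rm loc}$,
\[
\langle Dw,D(\chi^2w)\rangle\ge\tfrac14\|D(\chi w)\|^2-C\int\omega_\chi w^2 .
\]
\end{lemma}

\begin{proof}
Integration by parts and $\e^2w''=\e Dw-w$ give
\[
\|\chi'\e w'\|^2=\int\chi'^2w(w-\e Dw)-2\e^2\int\chi'\chi''ww' .
\]
By Young's inequality, $\|\chi'\e w'\|^2\le\eta\|\chi Dw\|^2+C_\eta\int\omega_\chi w^2$ for every $\eta>0$. With $r=2\chi'\e w'+\e\chi''w$ we have
\[
D(\chi w)=\chi Dw+r,\qquad D(\chi^2w)=\chi\,(\chi Dw+2r+2\e w\chi'^2/\chi).
\]
Choose $\eta$ small. Up to errors $C\int\omega_\chi w^2$, the left side of the claim is then at least $\frac34\|\chi Dw\|^2$, while $\|D(\chi w)\|^2$ is at most $3\|\chi Dw\|^2$.
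\end{proof}

\section{Setting}\label{s:set}

\subsection{Existence of solutions}

Let $g$ be the stationary solution of $dg=-(D^2+1)g\,dt+\sqrt{2/\beta}\,dW$ on $\R$. It is continuous in $(t,x)$. A \emph{solution on an open interval $I$} is a distributional solution $v$ of \eqref{e:v} with
\[
v-g\in C([0,\infty),L^2_{\rm loc}(I))\cap L^2_{\rm loc}([0,\infty),H^2_{\rm loc}(I)).
\]
No boundary or growth condition is imposed. For two solutions with the same noise, Lemma~\ref{l:loc} shows that $w=v_1-v_2$ satisfies
\begin{multline}\label{e:diff}
\frac12\frac d{dt}\|\chi w\|^2+\frac14\|D(\chi w)\|^2+\int\chi^2w^2\max\{\tfrac14w^2,\tfrac34v_1^2\}\\
\le\tau\|\chi w\|^2+C\int\omega_\chi w^2
\end{multline}
for every cut-off supported in $I$. We used that $v_1^2+v_1v_2+v_2^2$ dominates the maximum. The bound by $\frac34v_1^2$ is the one exploited in \cite{BBY}.

\begin{lemma}\label{l:diff}
Let $w$ be as above and $\varrho(x)=\exp(-\sqrt{1+x^2})$.
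\begin{enumerate}
\item[(a)] If $(x-2,x+2)\subset I$, then $\|w(t)\|^2_{L^2(x-1,x+1)}\le C$ for $t\ge1$.
\item[(b)] If $(-L,L)\subset I$ and $L\ge2$, then
\[
\|\varrho w(t)\|^2_{L^2(1-L,L-1)}\le e^{Ct}\big(\|\varrho w(0)\|^2_{L^2(-L,L)}+e^{-2L}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $y=\|\chi w\|^2$. For (a) take a translate of a fixed cut-off. Since $\omega_\chi\le C\chi$, inequality \eqref{e:diff} gives $y'\le C-cy^2$.

For (b) take $\chi=\varrho\phi^4$, where $\phi=1$ on $[1-L,L-1]$ and $\phi$ is supported in $(-L,L)$ with bounded derivatives. Where $\phi=1$ we have $\omega_\chi\le C\chi^2$. Elsewhere $\omega_\chi\le C\varrho\chi$, and $C\varrho\chi w^2-\frac14\chi^2w^4\le C^2\varrho^2$. Hence $y'\le C(y+e^{-2L})$.
\end{proof}

On a bounded interval we prescribe the values $a,b\in\C$ of $z_v$ at the endpoints, that is, we prescribe $v$ and $v'$. After subtraction of a smooth function, \eqref{e:v} is then a standard gradient equation in $L^2(I)$ with one-sided Lipschitz drift, and it is globally well posed \cite{DZ1,DZ2}. Its solution is a solution on $I$ in the above sense, because the difference of the two Ornstein--Uhlenbeck processes solves a homogeneous parabolic equation and is smooth inside $I$.

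For $v_0\in\cX$ let $v^L$ be the solution on $(-L,L)$ with $a=b=0$, started from the restriction of $v_0$. By Lemma~\ref{l:diff}(b) and \eqref{e:diff}, the $v^L$ converge as $L\to\infty$ to a solution $v$ on $\R$. This solution is unique, and
\begin{equation}\label{e:speed}
\|v(t)-v^L(t)\|_{L^2(-R,R)}\le Ce^{R+Ct-L}\qquad(L\ge R+2),
\end{equation}
whatever $v_0$ is. So \eqref{e:v} generates a continuous random dynamical system $\varphi$ on $\cX$ and a Feller semigroup $P_t$.

\subsection{Basics on Gibbs measures}

Let $\xi$ be white noise in $x$ and solve $Dv=\beta^{-1/2}\xi$. By \eqref{e:amp},
\[
A_v(x)=A_v(0)+\beta^{-1/2}G_\e(x),\qquad G_\e(x)=-i\int_0^xe^{-is/\e}\xi(ds).
\]
Thus $z_v$ is a homogeneous Gaussian Markov process in $\C$. We have $\E|G_\e(x)-G_\e(y)|^2=|x-y|$, and the covariance matrix of $G_\e(1)$ lies between $c$ and $1$. Let $p_\ell(a,b)$ be the transition density of $z_v$, and let $\gamma_I^{a,b}$ be the law of $v$ on $I$ given the data $a,b$ at the endpoints. This Gaussian bridge has Cameron--Martin space $H_0^2(I)$ with squared norm $\beta\|Dw\|^2$. Set
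\[
\mu_I^{a,b}\propto e^{-\beta\int_IV(v)}\gamma_I^{a,b},\qquad
Z_{|I|}(a,b)=p_{|I|}(a,b)\int e^{-\beta\int_IV(v)}\,d\gamma_I^{a,b}.
\]
The kernels $Z_\ell$ form a semigroup. Under $\mu_I^{a,b}$, the data at finitely many points have a density proportional to the product of the corresponding kernels. Given $v$ outside a subinterval $B$, its law on $B$ is the Gibbs measure $\mu_B$ with matching data. We write $\Var_B$ and $\Ent_B$ for variance and entropy under this conditional law, where $\Ent f=\mu(f\log f)-\mu(f)\log\mu(f)$.

The dynamics on $I$ with data $a,b$ is reversible for $\mu_I^{a,b}$. Its Dirichlet form is the closure of
\[
\cE(f)=\beta^{-1}\int\|\nabla f\|^2_{L^2(I)}\,d\mu_I^{a,b}
\]
on smooth cylinder functions \cite{DZ1,DZ2}. Inequalities involving $\cE$ are proved for such functions.

We use four classical facts \cite{BGL}, which extend to our measures by finite-dimensional approximation.
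\begin{itemize}
\item If $V$ is replaced by a potential with second derivative at least $1$, then $2\Var f\le2\cE(f)$ and $\Ent f^2\le2\cE(f)$. This remains true after conditioning on a convex set (Bakry--\'Emery).
\item Multiplying the measure by $e^\psi$ multiplies the constants in these inequalities by at most $e^{\sup\psi-\inf\psi}$ (Holley--Stroock).
\item If the energy is $k$-convex for a Hilbert norm, then linear functionals of norm one are sub-Gaussian about their mean, with variance parameter $1/(k\beta)$ (Herbst).
\item If $\Ent f^2\le K\cE(f)$, then $\Var f\le K\cE(f)$, and the semigroup at time $s$ is a contraction from $L^2$ to $L^p$ for $p\le1+e^{4s/K}$ (Gross).
\end{itemize}

\subsection{Bounds uniform in the boundary data}

\begin{lemma}\label{l:int}
There is $M_0=M_0(\e_0)$ such that for all $I,a,b$, all $x\in I$ at distance at least $1$ from $\partial I$, and all $M\ge M_0$,
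\[
\mu_I^{a,b}(|z_v(x)|>M)\le e^{-c\beta M^2}\le\tfrac14 .
\]
\end{lemma}

\begin{proof}
By conditioning we may take $I=(x-1,x+1)$. By \eqref{e:poi}, the Hessian of the energy $\frac12\|Dv\|^2+\int V(v)$ in a direction $w\in H_0^2(I)$ is at least $\|Dw\|^2-\|w\|^2\ge\frac12\|Dw\|^2$. By \eqref{e:poi} again, both components of $z_v(y)$, $y\in I$, are therefore sub-Gaussian about their means with variance parameter $C/\beta$.

It remains to bound the mean $m=\E v$. Gaussian integration by parts gives
\[
D^2m+m^3+(3s_2-\tau)m+s_3=0,\qquad s_k=\E(v-m)^k,
\]
and $|s_2|,|s_3|\le C$ by the first step. Test this equation with $\chi^2m$, where $\chi$ is a fixed cut-off in $I$ equal to $1$ near $x$. Lemma~\ref{l:loc} yields
\[
\tfrac14\|D(\chi m)\|^2+\int\chi^2m^4\le C\int(\chi m^2+\chi^2|m|)\le C+\int\chi^2m^4 .
\]
Now \eqref{e:poi} gives $|z_m(x)|\le C$.
\end{proof}

We measure the interaction across an interval of length $\ell$ by
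\[
\kappa(\ell)=\sup_{a,a',b,b'\in\C}\log\frac{Z_\ell(a,b)Z_\ell(a',b')}{Z_\ell(a,b')Z_\ell(a',b)} .
\]
Let $\kappa_0(\ell)$ be the same supremum over data of modulus at most $M_0$. Integrating either variable against a positive kernel does not increase such a supremum, so $\kappa$ is non-increasing. From the product form of the densities we obtain, under every $\mu_I^{a,b}$:
\begin{equation}\label{e:psi}
\parbox{0.85\textwidth}{the joint law of $v$ to the left of $x$ and $v$ to the right of $x+\ell$ has a density in $[e^{-\kappa(\ell)},e^{\kappa(\ell)}]$ with respect to the product of the two marginals.}
\end{equation}

\begin{lemma}\label{l:kappa}
We have $\kappa(\ell+2)\le\kappa_0(\ell)+\log4$ and $\kappa(3)\le C\beta$. Moreover, for $\ell\ge3$ and $r\in\N$,
\[
\kappa(r\ell)\le\kappa(\ell)\big(1-e^{-\kappa(\ell)/2}\big)^{r-1}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{l:int},
\[
\tfrac12Z_{\ell+2}(a,b)\le\int_{|z|,|z'|\le M_0}Z_1(a,z)Z_\ell(z,z')Z_1(z',b)\,dz\,dz'\le Z_{\ell+2}(a,b).
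\]
The cross-ratios of the middle expression are at most $e^{\kappa_0(\ell)}$, which proves the first claim. For bounded data we have $e^{-C\beta}\le Z_1\le e^{C\beta}$. The upper bound holds since $V$ is bounded below. The lower bound follows from Jensen's inequality, since the bridge has bounded mean and variance. This proves the second claim.

The last claim is Birkhoff's theorem \cite{Bi}: a positive kernel whose image has projective diameter $\kappa$ contracts the projective metric by $\tanh(\kappa/4)\le1-e^{-\kappa/2}$.
\end{proof}

\section{Invariant measure for the SPDE}\label{s:mix}

\subsection{Estimates on a fixed interval}

We begin with crude bounds, which hold for all boundary data.

\begin{lemma}\label{l:crude}
Let $|I|\ge1$ and $\mu=\mu_I^{a,b}$, and let $P^I_t$ be the corresponding semigroup.
\begin{enumerate}
\item[(a)] $\Ent f^2$ and $\Var f$ are at most $e^{C\beta|I|}\cE(f)$.
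\item[(b)] $\sup|P_2^If|^2\le e^{C\beta|I|}\mu(f^2)$.
\item[(c)] There is $C_1=C_1(\e_0)$ such that $\mu(\mathcal N)\le e^{-C_1\beta|I|}$ implies
$\int_{\mathcal N}(f-\mu f)^2d\mu\le5\,\cE(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), write $V$ as the sum of a bounded function and a function with second derivative at least $1$.

For (b), let $w$ be the difference of two solutions with the same noise and the same boundary data. Then $y=\|w\|^2$ satisfies $y'\le2y-y^2/(2|I|)$, so $y(1)\le C|I|$. Since the drift is one-sided Lipschitz with constant $1$, Wang's Harnack inequality \cite{DRW} gives
\[
(P_1^If(v_1))^2\le e^{C\beta\|v_1-v_2\|^2}P_1^If^2(v_2).
\]
Together these imply $(P_2^If(v_1))^2\le e^{C\beta|I|}P_2^If^2(v_2)$ for all $v_1,v_2$. Integrate over $v_2$ with respect to $\mu$.

For (c), assume $\mu f=0$. The spectral theorem gives $\mu((f-P_2^If)^2)\le2\cE(f)$. Hence $\int_{\mathcal N}f^2d\mu\le4\cE(f)+2\mu(\mathcal N)\sup|P_2^If|^2$, and we apply (b) and (a).
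\end{proof}

\subsection{Reduction to blocks}

Fix $\ell\ge3$ and write $\kappa=\kappa(\ell)$. An \emph{$n$-block} is an interval $(j\ell,(j+n)\ell)$ with $j\in\mathbb Z$, and a $1$-block is a \emph{cell}. For \eqref{e:law} it is essential that the loss in the next result is only a power of $e^\kappa$.

\begin{prop}\label{p:block}
Let $\mu=\mu_\Lambda^{a,b}$, where $\Lambda$ is a block of at least two cells. There is $n_0\le Ce^{2\kappa}$ such that
\begin{align}
\Ent_\mu f&\le C\sum_{B\subset\Lambda,\ |B|\le n_0\ell}\mu(\Ent_Bf)\qquad(f\ge0),\label{e:ent}\\
\Var_\mu f&\le Ce^{9\kappa}\sum_{B\subset\Lambda,\ |B|=2\ell}\mu(\Var_Bf),\label{e:var}
\end{align}
where the sums run over blocks.
\end{prop}

\begin{proof}
For \eqref{e:ent} we use the bisection argument of Cesi \cite{Ce}. Let $\Lambda$ be the union of a left block $\Lambda_1$ and a right block $\Lambda_2$ that overlap in $r$ cells, and put $\eta=e^{\kappa(r\ell)}-1$. For $\mu f=1$ let $f_i$ be the conditional expectation of $f$ given $v$ outside $\Lambda_i$. By \eqref{e:psi} and Pinsker's inequality,
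\[
\mu(f_1f_2)-1\le\eta\,\mu|f_1-1|\;\mu|f_2-1|\le2\eta\Ent f .
\]
The entropy inequality therefore gives
\[
\Ent f_1+\Ent f_2=\mu(f\log(f_1f_2))\le\Ent f+\log\mu(f_1f_2)\le(1+2\eta)\Ent f.
\]
Since $\Ent f=\Ent f_i+\mu(\Ent_{\Lambda_i}f)$, we obtain
\begin{equation}\label{e:two}
(1-2\eta)\Ent f\le\mu(\Ent_{\Lambda_1}f)+\mu(\Ent_{\Lambda_2}f).
\end{equation}

Let $n_0$ be a large multiple of $e^{2\kappa}$. Let $K(n)$ be the best constant in \eqref{e:ent} over all blocks of at most $n$ cells and all data, so that $K(n_0)\le1$. For an $n$-block with $n>n_0$ put $r=\lfloor\sqrt n/2\rfloor$. Then $\eta\le1/(4r)$ by Lemma~\ref{l:kappa}. Average \eqref{e:two} over $r$ disjoint overlaps in the middle half of the block. A sub-block is counted twice for at most one of them. So \eqref{e:ent} holds for this block with constant
\[
(1-\tfrac1{2r})^{-1}(1+\tfrac1r)K(3n/4)\le(1+Cn^{-1/2})K(3n/4).
\]
Iteration gives $\sup_nK(n)\le C$. This proves \eqref{e:ent} and, by linearization at $f=1$, the same inequality for the variance.

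For \eqref{e:var} it now suffices to show, for an $m$-block with $m\ge2$ and arbitrary data, that
\begin{equation}\label{e:hyb}
\Var f\le me^{3\kappa}\sum_{|B|=2\ell}\mu(\Var_Bf).
\end{equation}
Indeed, $\mu(\Var_Bf)$ increases with $B$, and each $2$-block lies in at most $n_0^2$ of the blocks in \eqref{e:ent}.

We use canonical paths, as for lattice spin systems \cite{Ma}. Number the endpoints of the cells $0,\dots,m$, and let $X,Y$ be independent samples. For $0\le k<m$ let $X^k$ equal $Y$ to the left of $k$ and $X$ to the right of $k+1$. Fill the remaining cell with a fresh sample of the Gibbs measure with matching data. Then $X^0$ and $X^{m-1}$ are independent with law $\mu$.

The configurations $X^k$ and $X^{k+1}$ agree outside the block $B$ between $k$ and $k+2$. Compare their joint law with the law obtained by sampling the outside of $B$ from $\mu$ and filling $B$ twice independently. The density is a product of three factors:
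\begin{itemize}
\item The two outer parts are independent instead of jointly distributed. This gives at most $e^\kappa$ by \eqref{e:psi}.
\item Given the outer parts, with data $z_-,z_+$ at $\partial B$, the datum $z$ of $X$ at $k+1$ has density proportional to $Z_{(k+1)\ell}(a,z)Z_\ell(z,z_+)$ instead of $Z_\ell(z_-,z)Z_\ell(z,z_+)$. Since $Z_{(k+1)\ell}(a,\cdot)$ is a mixture of functions $Z_\ell(a',\cdot)$, this gives at most $e^\kappa$.
\item In the same way the datum of $Y$ at $k+1$ gives at most $e^\kappa$.
\end{itemize}
Thus $\E(f(X^k)-f(X^{k+1}))^2\le2e^{3\kappa}\mu(\Var_Bf)$. Telescoping and the Cauchy--Schwarz inequality prove \eqref{e:hyb}.
\end{proof}

\subsection{Exponential mixing}

\begin{theorem}\label{t:mix}
For all $\nu\in\R$ and $\sigma>0$, equation \eqref{e:SH} has exactly one invariant probability measure $\mu$ on $L^2_{\rm loc}(\R)$. It is reversible and translation invariant, and $\mu(F)$ is real analytic in $\nu\in\R$ for every local observable $F$.

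Let $\lambda(\nu,\sigma)$ be the supremum of all $\lambda$ such that, for every local observable $F$,
\[
\sup_{u_0\in L^2_{\rm loc}}|\E F(u(t;u_0))-\mu(F)|=O(e^{-\lambda t})\qquad\text{as }t\to\infty.
\]
Then, with $c,C>0$ uniform on bounded sets of parameters,
\[
\lambda(\nu,\sigma)\ge c\,\sigma^{4/3}\exp(-C|\nu|^{3/2}/\sigma^2).
\]
\end{theorem}

\begin{proof}
We work with \eqref{e:v}. For $L\in\ell\N$ let $\mu_L=\mu^{0,0}_{(-L,L)}$, with semigroup $P_t^L$ and spectral gap $\lambda_L$. By \eqref{e:var} and Lemma~\ref{l:crude}(a),
\[
\lambda_*:=\inf_{L\in\ell\N}\lambda_L\ge c\,e^{-9\kappa(\ell)-C\beta\ell}>0 .
\]
Likewise, \eqref{e:ent} gives $\Ent_{\mu_L}f^2\le K\cE(f)$. In this proof $K$ denotes constants independent of $L$, $t$ and $v_0$.

By Gross's theorem, $P^L_s$ is a contraction from $L^2(\mu_L)$ to $L^p(\mu_L)$ for $p=L$ and $s=K\log L$. Jensen's inequality and Lemma~\ref{l:crude}(b), applied to $|f|^{p/2}$, give $\sup|P_2^Lf|\le e^{C\beta L/p}\|f\|_{L^p(\mu_L)}$. We use the spectral gap for the remaining time and then \eqref{e:speed}. For a local observable $F$ and large $L$ this yields
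\begin{equation}\label{e:main}
\sup_{v_0}|P_tF(v_0)-\mu_L(F)|\le KL^Ke^{-\lambda_*t}+Ke^{Ct-L}.
\end{equation}

Let $L=L(t)$ be the first element of $\ell\N$ above $(C+\lambda_*)t$. Then $\sup P_tF-\inf P_tF\le Kt^Ke^{-\lambda_*t}$ for large $t$. The supremum decreases in $t$ and the infimum increases, so $P_tF$ converges uniformly at this rate to a constant. By \eqref{e:main} the constant is $\lim_L\mu_L(F)$.

Lemma~\ref{l:int} bounds the local $H^1$-moments of $\mu_L$, so these measures are tight in $\cX$. Hence they converge to a measure $\mu$, and so does the law of every solution. By the Feller property $\mu$ is invariant, and it is the only invariant measure. Uniqueness implies translation invariance. Reversibility passes to the limit by \eqref{e:speed}. For $\ell=3$ we have $\lambda_*\ge e^{-C\beta}$, and the choice $\e=\max(|\nu|^{1/2},\sigma^{2/3})$ gives the stated bound.

For analyticity fix a larger $\e$, keep $\beta$ fixed and vary $\tau\in(-1,1)$. The operator $T$ with kernel $Z_3$ on $C_b(\C)$ is an entire function of $\tau$. So is the operator $T_F$ obtained by inserting $F$ into the integral defining $Z_{2R}$, where $F$ depends on $(-R,R)$ and $R\in3\N$. Since $\kappa(3)<\infty$, Birkhoff's theorem \cite{Bi} shows that the normalized powers of $T$ converge geometrically to a rank-one projection $\psi\otimes\psi^*$. Therefore
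\[
\mu(F)=\lim_L\mu_L(F)=\psi^*(T_F\psi)/\psi^*(T_1\psi).
\]
The leading eigenvalue is simple and isolated, so $\psi$ and $\psi^*$ can locally be chosen analytic in $\tau$.
\end{proof}

Let $\gap(\nu,\sigma)$ be the spectral gap of \eqref{e:SH} in $L^2(\mu)$. For every $\ell\ge3$ and every smooth local cylinder function $F$ of $v$ we have
\begin{equation}\label{e:sand}
\inf_{L\in\ell\N}\lambda_L\le\frac{\lambda(\nu,\sigma)}{\e^2}\le\frac{\gap(\nu,\sigma)}{\e^2}
\le\frac{\beta^{-1}\mu(\|\nabla F\|^2)}{\Var_\mu F}.
\end{equation}
The first inequality was just proved. The second follows from the spectral theorem, since local observables are dense. For the third, let $L\to\infty$ and then $t\to0$ in $\mu_L(F(F-P^L_tF))\le t\cE(F)$.

\section{Size of the spectral gap}\label{s:gap}

\begin{theorem}\label{t:arr}
As $\nu\downarrow0$ and $\sigma^2/\nu^{3/2}\to0$,
\[
\frac{\sigma^2}{\nu^{3/2}}\log\frac{\lambda(\nu,\sigma)}{\nu}\longrightarrow-\frac{16\sqrt2}{9},
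\]
and the same holds for $\gap(\nu,\sigma)$.
\end{theorem}

In this section $\e=\sqrt\nu$, $\tau=1$ and $\e_0=1$. Unmarked limits refer to $\e\to0$, $\beta\to\infty$, and $o_\ell(1)$ is a quantity independent of $\e,\beta$ that vanishes as $\ell\to\infty$. Boundary data now denote the values of $A_v$, which differ from those of $z_v$ by rotations.

The mean of $V(r\cos\theta)$ over $\theta$ is
\[
U(r)=\tfrac3{32}(r^2-r_*^2)^2,\qquad r_*=2/\sqrt3 .
\]
Define
\[
H(A)=\int_I|A'|^2+U(|A|),\qquad h(r)=2\Big|\int_{r_*}^r\sqrt{U}\Big|,\qquad E_*=2h(0)=\frac{8\sqrt2}9 .
\]
Let $S_\ell(a,b)$ be the minimum of $H$ over functions with boundary values $a,b$ on an interval of length $\ell$. Set $\cJ=H-S_\ell(a,b)$ on such $H^1$-functions, and $\cJ=\infty$ otherwise. Since $\beta=2\nu^{3/2}/\sigma^2$, we have to show that the two middle terms of \eqref{e:sand} are $e^{-\beta(E_*+o(1))}$.

\subsection{Large deviations on a fixed interval}

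\begin{lemma}\label{l:ldp}
Fix $I$ of length $\ell$. Consider a sequence with $\e\to0$, $\beta\to\infty$ and boundary data converging to $a,b$. Then $\beta^{-1}\log Z_\ell\to-S_\ell(a,b)$. Under the Gibbs measure, $A_v$ satisfies a large deviation principle in $C(\bar I,\C)$ with speed $\beta$ and good rate function $\cJ$.
\end{lemma}

\begin{proof}
The covariance matrix of $G_\e(x)$ converges uniformly to $\frac x2\mathrm{Id}$. Hence $\beta^{-1}\log p_\ell\to-|a-b|^2/\ell$. Under the Gaussian bridge, the mean of $A_v$ converges uniformly to the linear interpolation of $a$ and $b$. Also, $\beta$ times its covariance converges to that of a planar Brownian bridge with variance $\frac12$ per component and unit length.

The finite-dimensional marginals thus satisfy the large deviation principle by the G\"artner--Ellis theorem. Increments have variance at most $|x-y|/\beta$, so Gaussian concentration of the $C^{1/4}$-norm gives exponential tightness. It follows that the bridges satisfy the principle in $C(\bar I,\C)$ with rate $\int|A'|^2-|a-b|^2/\ell$; see \cite[Chapter 4]{DeZ}.

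The functionals $A\mapsto\int V(\re(Ae^{ix/\e}))$ are uniformly bounded below and uniformly Lipschitz on bounded sets. They converge pointwise, and hence uniformly on compact sets, to $\int U(|A|)$. Varadhan's lemma gives both claims.
\end{proof}

We obtain statements that are uniform over $|a|,|b|\le M$ from this lemma by passing to subsequences along which the data converge.

\subsection{The energy landscape}

\begin{lemma}\label{l:geo}
Let $|I|=\ell$ and fix $M$. The following holds uniformly for $|a|,|b|\le M$.
\begin{enumerate}
\item[(a)] $S_\ell(a,b)=h(|a|)+h(|b|)+o_\ell(1)$.
\item[(b)] There are $A^0,A^1$ with $\cJ(A^i)=o_\ell(1)$ that agree on the outer thirds of $I$. On the middle third both have modulus $r_*$, and $A^1$ makes one more turn than $A^0$.
\item[(c)] If $|A|\le r<r_*$ somewhere in the middle third, then $\cJ(A)\ge2h(r)-o_\ell(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
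On the outer thirds move radially from $a$ and from $b$ towards the circle of radius $r_*$, along solutions of $|r'|=\sqrt{U(r)}$. Correct these on a unit interval so that they reach the circle. The cost is $h(|a|)+h(|b|)+o_\ell(1)$. On the middle third rotate at constant speed through an angle of at most $4\pi$, which costs $O(1/\ell)$. This defines $A^0$ and $A^1$ and gives the upper bound in (a).

Conversely, we only need to consider functions whose energy is bounded independently of $\ell$. For these, each outer third contains a point where $|A|=r_*+o_\ell(1)$. The lower bound in (a), and then (c), follow from $|A'|^2+U(|A|)\ge|\frac d{dx}h(|A|)|$.
\end{proof}

Lemmas~\ref{l:kappa}, \ref{l:ldp} and \ref{l:geo}(a) give the weak interaction announced in the introduction:
\begin{equation}\label{e:weak}
\limsup\beta^{-1}\kappa(\ell)=o_\ell(1).
\end{equation}
Next we show that no well of $H$ is essentially deeper than one phase slip.

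\begin{lemma}\label{l:path}
There is $E_\ell=E_*+o_\ell(1)$, independent of $a,b\in\C$, with the following property for large $\ell=|I|$. Any $A_0,A_1\in H^1(I)$ with boundary values $a,b$ are joined by an $L^2$-continuous path of such functions on which $H\le\max(H(A_0),H(A_1))+E_\ell$.
\end{lemma}

\begin{proof}
Take $I=(0,\ell)$. Let $r_0$ minimize $H$ among non-negative functions with boundary values $|a|,|b|$. Let $r_1$ be the minimizer under the additional constraint $r_1(\ell/2)=0$. We claim that
\begin{equation}\label{e:pin}
H(r_1)-H(r_0)\le E_*+o_\ell(1)\qquad\text{uniformly in }a,b.
\end{equation}
Where $r_0>r_*$ we have $r_0''=\frac12U'(r_0)\ge c(r_0-r_*)^2$. The maximum principle for this ODE gives $r_0\le r_*+C(x^{-2}+(\ell-x)^{-2})$. So, for a large constant $C'$ and large $\ell$, the function
\[
s(x)=(r_*+C'\ell^{-2})\tanh(|x-\ell/2|/\sqrt8)
\]
exceeds $r_0$ at the ends of the middle third. Its energy on that third is $E_*+o_\ell(1)$. Replacing $r_0$ there by $r_0\wedge s$ proves \eqref{e:pin}.

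We now join any $A$ to a function that depends only on $a$ and $b$. By moving along a short segment in $H^1$, at an arbitrarily small cost, we may assume that $A$ is piecewise linear without interior zeros. Then $A=re^{i\theta}$ with $\theta$ Lipschitz, and $H(A)=H(r)+\int r^2\theta'^2$. Recall that $H(r)$ is a convex functional of $r^2$.

First keep $\theta$ fixed and interpolate linearly between $r^2$ and $(r\wedge r_1)^2$. The term $\int r^2\theta'^2$ does not increase, and
\[
H(r\wedge r_1)=H(r)+H(r_1)-H(r\vee r_1)\le H(r)+H(r_1)-H(r_0).
\]
By convexity and \eqref{e:pin}, the energy rises by at most $E_*+o_\ell(1)$.

The modulus now vanishes at $\ell/2$, so the phases on the two halves can be changed separately. On each half interpolate linearly between $\theta$ and its value at the outer endpoint, or the constant $0$ if the boundary value there vanishes. This does not increase the energy.

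Finally interpolate between $(r\wedge r_1)^2$ and $r_1^2$. By convexity and the minimality of $r_1$, this does not increase the energy either.
\end{proof}

\subsection{Lower bound for the rate}

The next proof adapts the chaining argument of Holley, Kusuoka \& Stroock \cite{HKS} to infinite dimensions.

\begin{prop}\label{p:hks}
Fix a large $\ell=|I|$, $M>0$ and $\delta\in(0,1)$. For small $\e$, large $\beta$ and all $|a|,|b|\le M$, the measure $\mu=\mu_I^{a,b}$ satisfies
\[
\Var f\le e^{\beta(E_\ell+7\delta)}\cE(f).
\]
\end{prop}

\begin{proof}
We argue along a sequence as in Lemma~\ref{l:ldp}. The set $Q=Q(A)=\{v:\|A_v-A\|<\delta\}$ is convex, and on it $\|v-\re(Ae^{ix/\e})\|^2<\delta^2$. Adding this square to the energy makes the second derivative of the potential at least $1$. Writing $f_Q$ for the mean of $f$ over $Q$, we therefore have
\begin{equation}\label{e:ball}
\int_Q(f-f_Q)^2d\mu\le e^{\beta\delta}\cE(f),\qquad
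\mu(Q\cap Q')(f_Q-f_{Q'})^2\le4e^{\beta\delta}\cE(f),
\end{equation}
where the second bound, for two such sets, follows from the first.

The function $\cJ$ is lower semicontinuous in $L^2$. So the compact set $\{\cJ\le C_1\ell+1\}$ is covered by finitely many open $L^2$-balls $O_i$, with centres $A_i$ in this set and radii at most $\delta$, such that $\cJ\ge\cJ(A_i)-\delta$ on the closure of $O_i$. We identify $v$ with $A_v$, and let $\mathcal N$ be the complement of $\bigcup_iO_i$. By Lemma~\ref{l:ldp}, eventually
\[
\mu(O_i)\le e^{-\beta(\cJ(A_i)-2\delta)},\qquad \mu(\mathcal N)\le e^{-C_1\beta\ell}.
\]

Join $A_i$ to $A_j$ by Lemma~\ref{l:path}, and choose finitely many points on the path at consecutive distances less than $\delta$. The intersection of two consecutive sets $Q$ is an open neighbourhood of a point of the path. Its measure is thus eventually at least $e^{-\beta(\cJ(A_i)+\cJ(A_j)+E_\ell+\delta)}$. Since $O_i\subset Q(A_i)$, the bounds \eqref{e:ball} give
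\[
\int_{O_i}\int_{O_j}(f(v)-f(\tilde v))^2\,d\mu\,d\mu\le Ke^{\beta(E_\ell+6\delta)}\cE(f),
\]
with $K$ independent of $\e$, $\beta$ and $f$. Finally,
\[
\Var f\le\frac12\sum_{i,j}\int_{O_i}\int_{O_j}(f(v)-f(\tilde v))^2\,d\mu\,d\mu+\int_{\mathcal N}(f-\mu f)^2d\mu+\mu(\mathcal N)\Var f .
\]
The second term is bounded by Lemma~\ref{l:crude}(c), and the third is absorbed on the left.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{t:arr}]
Fix a large $\ell$. For a $2$-block $B\subset(-L,L)$ let $B^+$ be its $1$-neighbourhood in $(-L,L)$. Let $\mathcal N$ be the event that a datum at $\partial B$ has modulus larger than $M$. By Lemma~\ref{l:int} we can choose $M=M(\ell)$ such that $\mu_{B^+}(\mathcal N)\le e^{-C_1\beta|B^+|}$ for all data at $\partial B^+$ compatible with $\mu_L$. Since $\mathcal N$ is determined by the outside of $B$, Lemma~\ref{l:crude}(c) gives
\[
\mu_{B^+}(1_{\mathcal N}\Var_Bf)\le\int_{\mathcal N}(f-\mu_{B^+}f)^2d\mu_{B^+}
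\le5\beta^{-1}\mu_{B^+}\big(\|\nabla f\|^2_{L^2(B^+)}\big).
\]
Outside $\mathcal N$ we apply Proposition~\ref{p:hks} to $\Var_Bf$. The intervals $B^+$ have bounded overlap, so \eqref{e:var} yields
\[
1/\lambda_L\le Ce^{9\kappa(\ell)}e^{\beta(E_{2\ell}+7\delta)}\qquad\text{for all }L\in\ell\N.
\]
By \eqref{e:sand} and \eqref{e:weak}, $\liminf\beta^{-1}\log(\lambda/\e^2)\ge-E_*-7\delta-o_\ell(1)$. Let $\delta\to0$ and $\ell\to\infty$.
\end{proof}

\subsection{Upper bound for the rate}

The slow observable is a smoothed winding number.

\begin{proof}[Proof of the upper bound in Theorem~\ref{t:arr}]
Fix a small $\delta>0$. Fix $M\ge M_0$ such that the bound in Lemma~\ref{l:int} is at most $e^{-\beta E_*}$. On intervals of length at least $1$, functions with boundary values bounded by $M$ and with $\cJ\le E_*$ satisfy $\|A'\|\le C$. Choose $m\in\N$ such that they oscillate by less than $\delta/2$ on every interval of length $2/m$. Then fix $\ell\in3\N$ so large that the errors $o_\ell(1)$ in Lemma~\ref{l:geo} are less than $\delta$. Below, $K$ may depend on these choices but not on $\e,\beta,N$.

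Define
\[
y_j=2m\int_{j/m}^{(j+1)/m}ve^{-ix/\e}dx=m\int_{j/m}^{(j+1)/m}\big(A_v+\overline{A_v}e^{-2ix/\e}\big)dx .
\]
As a functional of the amplitude, $y_j$ is $2$-Lipschitz in the supremum norm. It converges to the local mean as $\e\to0$, uniformly on compact sets. Let
\[
\Omega=\{(y,y')\in\C^2:\ |y|,|y'|>\delta,\ |y-y'|<\delta\}.
\]
Let $\Theta$ be a smooth function on $\C^2$, bounded together with its derivatives and invariant under simultaneous rotations, that equals the principal value of $\arg(y'/y)$ on $\Omega$. Let $\zeta$ be a cut-off equal to $1$ on $[-1,1]$, and put
\[
F=\sum_j\zeta_j\,\Theta(y_j,y_{j+1}),\qquad \zeta_j=\zeta(j/(mN)).
\]
We estimate $F$ under $\mu_L$ with $L$ large. The bounds pass to $\mu$ by weak convergence.

\emph{The Dirichlet form.} If $(y_{j-1},y_j)$ and $(y_j,y_{j+1})$ lie in $\Omega$, then
\[
\nabla_{y_j}F=(\zeta_{j-1}-\zeta_j)\nabla\arg y_j=O(1/N).
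\]
Otherwise $|\nabla_{y_j}F|\le K$. The $y_j$ depend on disjoint intervals, so
\[
\cE(F)\le K(N^{-1}+Np),
\]
where $p$ is any bound on the probabilities that $(y_j,y_{j+1})\notin\Omega$.

To find $p$, condition on the outside of the interval of length $\ell$ centred at $(j+1)/m$. Its data are bounded by $M$, except with probability $2e^{-\beta E_*}$. For such data consider the compact set $\{\cJ\le2h(2\delta)-\delta\}$. By Lemma~\ref{l:geo}(c), its elements satisfy $|A|>2\delta$ on the middle third. By the choice of $m$, for small $\e$ a fixed neighbourhood of this set is mapped into $\Omega$ by $(y_j,y_{j+1})$. By Lemma~\ref{l:ldp} we can thus choose $p$, independent of $N$ and $L$, with
\[
\limsup\beta^{-1}\log p\le-2h(2\delta)+\delta .
\]

\emph{The variance.} Consider the intervals $I_k=(2k\ell,(2k+1)\ell)$ contained in $(1-N,N-1)$. Given the outside of their union, the restrictions of $v$ to the $I_k$ are independent, and $F$ is a sum of functions of the single restrictions. Hence $\Var F\ge\sum_k\mu_L(\Var_{I_k}F)$.

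With probability at least $\frac12$ the data at $\partial I_k$ are bounded by $M$. In that case take $A^0,A^1$ from Lemma~\ref{l:geo}(b). The terms of $F$ that involve the middle third add up to the total change of the argument, and all other terms are the same for $A^0$ and $A^1$. So the two values of $F$ differ by $2\pi$ for small $\e$. On fixed small neighbourhoods of $A^0$ and $A^1$ they differ by at least $1$, whatever $v$ is outside $I_k$. Since $\cJ(A^i)<\delta$, Lemma~\ref{l:ldp} shows that eventually $\Var_{I_k}F\ge e^{-3\delta\beta}$. Thus $\Var F\ge K^{-1}Ne^{-3\delta\beta}$ for large $N$.

Insert both estimates into \eqref{e:sand} and let $N\to\infty$. We obtain $\gap/\e^2\le Kpe^{3\delta\beta}$, and therefore
\[
\limsup\beta^{-1}\log(\gap/\e^2)\le-2h(2\delta)+4\delta.
\]
The right side tends to $-E_*$ as $\delta\to0$.
\end{proof}

\section{Stabilization}\label{s:stab}

The criterion of \cite{BBY} for general noise uses the top of the numerical range of a random operator on the whole line. It is not suited to white noise, which leaves the solution small on arbitrarily long intervals. We localize the estimate and use the spectral gap to control the time that a perturbation spends in such intervals. In this section $\e=\sigma^{2/3}\le\e_0=1$ and $\beta=2$.

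\subsection{Local damping}

\begin{lemma}\label{l:good}
Let $I$ be an interval of length $k\in\N$. With $\mu$-probability at least $1-Ce^{-ck}$,
\[
\|\psi\|^2_{L^2(I)}\le Ck^2\big(\|D\psi\|^2_{L^2(I)}+\|v\psi\|^2_{L^2(I)}\big)\qquad\text{for all }\psi\in H^2(I).
\]
\end{lemma}

\begin{proof}
Let $2\eta>0$ be the infimum of $\|\cos(x/\e)\cos(x/\e+\alpha)\|_{L^2(0,1)}$ over $\e\le1$ and $\alpha\in\R$. Call $J=(j,j+1)$ \emph{good} if $|v-\cos((x-j)/\e)|\le\eta$ on $J$. For a good $J$, the identities \eqref{e:amp} give
\[
\|v\psi\|_{L^2(J)}\ge\eta|A_\psi(j)|-2\|D\psi\|_{L^2(J)}.
\]
Also $|\psi|\le|A_\psi(j)|+\sqrt k\,\|D\psi\|_{L^2(I)}$ on $I$. So the inequality holds whenever $I$ contains a good interval.

It suffices to show that $(0,1)$ is good with probability at least $c$ under $\mu^{a,b}_{(-2,3)}$, for all $a,b$. Successive conditioning then gives the bound for $\mu_L$. It passes to $\mu$ because being good is a closed condition.

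By Lemma~\ref{l:int}, the data at $-1$ and $2$ are bounded by $M_0$ with probability at least $\frac12$. Given this, the data at $0$ and $1$ have density at least $c$ on any fixed bounded set, since there $Z_1\ge c$ and $Z_3\le C$. So with probability at least $c$ the values $A_v(0)$ and $A_v(1)$ are so close to $1$ that the mean of the Gaussian bridge on $(0,1)$ is within $\eta/2$ of $\cos(x/\e)$.

The centred bridges are tight in $C[0,1]$, uniformly in $\e$. Hence some ball of radius $\eta/2$ has measure at least $c$, and by Anderson's inequality so has the centred ball. On this event the density of the Gibbs measure with respect to the bridge is at least $c$.
\end{proof}

\subsection{Result for the random attractor}

Let $L^2_\rho$ be the weighted space of \cite{BBY}, with $\rho(x)=(1+x^2)^{-\alpha/2}$ and $\alpha>1$.

\begin{theorem}\label{t:stab}
There is $c>0$ such that for $0<\sigma\le1$ and $|\nu|\le c\sigma^{4/3}$ the solutions of \eqref{e:SH} satisfy
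\[
\E\sup_{u_0,\tilde u_0\in L^2_{\rm loc}}\|u(t;u_0)-u(t;\tilde u_0)\|^2_{L^2_\rho}\le C_\rho\,e^{-c\sigma^{4/3}t}
\qquad\text{for }t\ge\sigma^{-4/3}.
\]
The random attractor in $L^2_\rho$ is a single point with law $\mu$, and it attracts the whole space in the pull-back sense.
\end{theorem}

\begin{proof}
Let $v$ be a solution of \eqref{e:v} whose initial condition has law $\mu$ and is independent of the noise. Let $w$ be its difference with any other solution. Fix a large integer $k$ and a cut-off $\chi$ supported in $(-2,2)$ with $\chi=1$ on $[-1,1]$. Put $\chi_j=\chi(x/k^2-j)$ and $m_j=\|\chi_jw\|^2$. Then $\omega_{\chi_j}\le Ck^{-4}(\chi_{j-1}^2+\chi_{j+1}^2)$.

The support of $\chi_j$ is covered by $4k$ adjacent intervals of length $k$. Let $\mathcal G_j$ be the event that the inequality of Lemma~\ref{l:good} holds on all of them. For large $k$ we have $\mu(\mathcal G_j)\ge\frac12$. From \eqref{e:diff},
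\[
m_j'\le\big(2\tau-q1_{\mathcal G_j}(v(t))\big)m_j+d\,(m_{j-1}+m_{j+1}),\qquad q=ck^{-2},\quad d=Ck^{-4}.
\]
By Lemma~\ref{l:diff}(a), $m_j(t)\le Ck^2$ for $t\ge1$. Let $X$ be an independent random walk that starts at $j$ and jumps to each neighbour at rate $d$. The Feynman--Kac formula gives
\begin{equation}\label{e:fk}
m_j(t)\le Ck^2e^{(2\tau+2d)(t-1)}\,\E^X\exp\Big(-q\int_1^t1_{\mathcal G_{X(t-s)}}(v(s))\,ds\Big).
\end{equation}
The right side does not depend on the second solution.

By Theorem~\ref{t:mix} and \eqref{e:sand}, the generator $\mathcal L$ of \eqref{e:v} has a spectral gap at least $c_0>0$, uniformly in $\e$ and $\tau$. Let $\mu(f^2)=1$ and $s=\Var_\mu f$. From $f^2\ge\frac12(\mu f)^2-(f-\mu f)^2$ we obtain
\[
\langle f,(-\mathcal L+q1_{\mathcal G_i})f\rangle_\mu\ge c_0s+q\big(\tfrac14(1-s)-s\big)\ge\tfrac q4,
\]
provided $q\le\frac45c_0$. Fix a path of $X$ and apply this bound between its jumps, using the Markov property of $v$. The expectation over $v$ of the exponential in \eqref{e:fk} is then at most $e^{-q(t-1)/4}$.

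Choose $k$ so large that also $2d\le q/16$, and let $|\tau|\le q/32$. Then $\E\sup m_j(t)\le Ce^{-qt/8}$ for all $j$ and $t\ge1$, where the supremum is over the second solution. Undoing the scaling and summing against the weight proves the estimate.

Let $\theta_t$ be the time shift of the noise. The sets $\varphi(t,\theta_{-t}\omega)\cX$ decrease in $t$, so their diameters in $L^2_\rho$ tend to zero almost surely. They lie in $L^2_\rho$ for large $t$, since each contains a point with law $\mu$, and $\mu(L^2_\rho)=1$ by Lemma~\ref{l:int}. Hence they shrink to a single random point with law $\mu$. It is invariant by continuity of $\varphi$.
\end{proof}

\subsection{Comments on the remaining cases}

An estimate as in Theorem~\ref{t:stab} with rate $r$ implies $\lambda(\nu,\sigma)\ge r/2$. By Theorem~\ref{t:arr}, it therefore cannot hold with $r$ of order $\sigma^{4/3}$ when $\nu\to0$ and $\nu/\sigma^{4/3}\to\infty$. We do not know whether the random attractor is still a single point in that regime, since uniqueness of the invariant measure does not imply synchronization in the absence of monotonicity.

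The proofs of Theorems~\ref{t:mix} and \ref{t:arr} use reversibility and one space dimension in an essential way. They do not cover coloured noise or the equation in the plane, and they do not give the prefactor in \eqref{e:law}.

\begin{thebibliography}{99}
\bibitem{BGL} D.~Bakry, I.~Gentil, M.~Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.
\bibitem{BDW} R.~Bauerschmidt, B.~Dagallier, H.~Weber. Holley--Stroock uniqueness method for the $\varphi^4_2$ dynamics. arXiv:2504.08606.
\bibitem{BG} N.~Berglund, B.~Gentz. Sharp estimates for metastable lifetimes in parabolic SPDEs: Kramers' law and beyond. \emph{Electron. J. Probab.} 18 (2013), no.~24.
\bibitem{BBS} L.~A.~Bianchi, D.~Bl\"omker, G.~Schneider. Modulation equation and SPDEs on unbounded domains. \emph{Comm. Math. Phys.} 371 (2019).
\bibitem{BBY} L.~A.~Bianchi, D.~Bl\"omker, M.~Yang. Additive noise destroys the random attractor close to bifurcation. \emph{Nonlinearity} 29 (2016), 3934--3960.
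\bibitem{BDV} D.~A.~Bignamini, F.~C.~De Vecchi, C.~Villanueva Mariz. Integration by parts and DLR equations for SPDEs on the whole line. arXiv:2611.14199.
\bibitem{Bi} G.~Birkhoff. Extensions of Jentzsch's theorem. \emph{Trans. Amer. Math. Soc.} 85 (1957).
\bibitem{BHP} D.~Bl\"omker, M.~Hairer, G.~A.~Pavliotis. Modulation equations: stochastic bifurcation in large domains. \emph{Comm. Math. Phys.} 258 (2005).
\bibitem{COS} P.~Caputo, S.~Ott, A.~Shapira. Relaxation time and topology in 1D $O(N)$ models. arXiv:2407.12610.
\bibitem{CCLR} T.~Caraballo, H.~Crauel, J.~A.~Langa, J.~C.~Robinson. The effect of noise on the Chafee--Infante equation: a nonlinear case study. \emph{Proc. Amer. Math. Soc.} 135 (2007).
\bibitem{Ce} F.~Cesi. Quasi-factorization of the entropy and logarithmic Sobolev inequalities for Gibbs random fields. \emph{Probab. Theory Related Fields} 120 (2001).
\bibitem{CF} H.~Crauel, F.~Flandoli. Additive noise destroys a pitchfork bifurcation. \emph{J. Dynam. Differential Equations} 10 (1998).
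\bibitem{DRW} G.~Da Prato, M.~R\"ockner, F.-Y.~Wang. Singular stochastic equations on Hilbert spaces: Harnack inequalities for their transition semigroups. \emph{J. Funct. Anal.} 257 (2009).
\bibitem{DZ1} G.~Da Prato, J.~Zabczyk. \emph{Ergodicity for Infinite Dimensional Systems}. Cambridge University Press, 1996.
\bibitem{DZ2} G.~Da Prato, J.~Zabczyk. \emph{Second Order Partial Differential Equations in Hilbert Spaces}. Cambridge University Press, 2002.
\bibitem{DeZ} A.~Dembo, O.~Zeitouni. \emph{Large Deviations Techniques and Applications}. 2nd ed., Springer, 1998.
\bibitem{EH} J.-P.~Eckmann, M.~Hairer. Invariant measures for stochastic partial differential equations in unbounded domains. \emph{Nonlinearity} 14 (2001).
\bibitem{FGS} F.~Flandoli, B.~Gess, M.~Scheutzow. Synchronization by noise. \emph{Probab. Theory Related Fields} 168 (2017).
\bibitem{Fu} T.~Funaki. The reversible measures of multi-dimensional Ginzburg--Landau type continuum model. \emph{Osaka J. Math.} 28 (1991).
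\bibitem{GT} B.~Gess, P.~Tsatsoulis. Lyapunov exponents and synchronisation by noise for systems of SPDEs. arXiv:2207.09820.
\bibitem{HKS} R.~Holley, S.~Kusuoka, D.~Stroock. Asymptotics of the spectral gap with applications to the theory of simulated annealing. \emph{J. Funct. Anal.} 83 (1989).
\bibitem{HS} R.~Holley, D.~Stroock. Logarithmic Sobolev inequalities and stochastic Ising models. \emph{J. Stat. Phys.} 46 (1987).
\bibitem{LA} J.~S.~Langer, V.~Ambegaokar. Intrinsic resistive transition in narrow superconducting channels. \emph{Phys. Rev.} 164 (1967).
\bibitem{Ma} F.~Martinelli. Lectures on Glauber dynamics for discrete spin models. In \emph{Lecture Notes in Math.} 1717, Springer, 1999.
\bibitem{NZ} V.~Nersesyan, M.~Zhao. Exponential mixing for the white-forced complex Ginzburg--Landau equation in the whole space. arXiv:2308.04918.
\bibitem{ST} M.~San Miguel, R.~Toral. Stochastic effects in physical systems. arXiv:cond-mat/9707147.
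\bibitem{Ze} B.~Zegarli\'nski. The strong decay to equilibrium for the stochastic dynamics of unbounded spin systems on a lattice. \emph{Comm. Math. Phys.} 175 (1996).
\end{thebibliography}

\end{document}
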